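\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\qQ}{\mathcal{Q}}
\newcommand{\tT}{\mathcal{T}}
\newcommand{\vV}{\mathcal{V}}
\newcommand{\HMF}{\mathrm{HMF}^{\mathrm{gr}}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
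\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\rk}{rk}

\title[Gepner type stability conditions on hybrid models]{Gepner type stability conditions on hybrid Landau--Ginzburg models and Thom--Sebastiani sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Toda conjectured that the graded matrix factorizations of a weighted homogeneous polynomial of degree $d$ carry a Bridgeland stability condition whose phases are raised by $2/d$ under the grade shift. We prove a global form of this statement, in which the affine space is replaced by any smooth variety contracted by $\C^*$ onto a projective variety, and the potential is an arbitrary function of degree $d$. In the affine case we describe the semistable objects purely in terms of matrix factorizations. We also prove a Thom--Sebastiani theorem: the tensor product of two semistable factorizations is semistable.
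\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $W\in\C[x_1,\dots,x_n]$ be homogeneous of degree $d>0$ for the weights $\deg x_i=a_i>0$. The grade shift $\tau$ of Orlov's category $\HMF(W)$ of graded matrix factorizations \cite{Orl} satisfies $\tau^d=[2]$. A stability condition $(Z,\pP)$ on this category is of \emph{Gepner type} with respect to $(\tau,2/d)$ if
\[
Z(\tau E)=e^{2\pi\ii/d}Z(E),\qquad \tau\pP(\phi)=\pP(\phi+2/d).
\]
For $W$ with an isolated singularity, Toda \cite[Conjecture~1.2]{Tod1} predicted that such a stability condition exists, with central charge $Z_G$ the supertrace of $e^{2\pi\ii/d}$.

If this is to be the natural notion of stability for Landau--Ginzburg branes, one should ask for more.
\begin{itemize}
\item It should exist for \emph{hybrid} models \cite{BMP}, in which a Landau--Ginzburg model varies over a projective base.
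\item Its semistable objects should have a description in terms of matrix factorizations. This is the first problem in \cite[Subsection~1.5]{Tod1}.
\item A sum of potentials in separate variables corresponds to a product of conformal field theories. So a tensor product of semistable branes should be semistable.
\end{itemize}
We address these three points.

\subsection{Hybrid Landau--Ginzburg models}
\begin{defi}\label{def:model}
A \emph{hybrid model} $(Y,W)$ of degree $d>0$ consists of
\begin{itemize}
\item a smooth complex projective variety $B$;
\item a graded $\oO_B$-algebra $S$ which is Zariski locally a polynomial algebra in finitely many variables of positive degrees, with $Y=\Spec_BS$;
\item a section $W\in H^0(B,S_d)$.
\end{itemize}
\end{defi}
Total spaces of positively graded vector bundles are the basic examples. By \cite{BB}, the definition covers every smooth quasi-projective variety with an action of the multiplicative monoid $\C$ whose fixed locus is projective. There is no condition on the critical locus of $W$, and $W=0$ is allowed.

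The category $\HMF(Y,W)$ is recalled in Subsection~\ref{ss:MF}. Its objects are represented by factorizations $E^0\to E^1\to E^0(d)$ of $W$ with $E^i$ locally free graded $S$-modules. A homomorphism $Z_B\colon K(B)\to\C$ gives the central charge
\begin{equation}\label{eq:ZG}
Z_G(E)=\sum_{j\in\Z}e^{-2\pi\ii j/d}\Bigl(Z_B\bigl((E^0|_B)_j\bigr)-Z_B\bigl((E^1|_B)_j\bigr)\Bigr).
\end{equation}
When $B$ is a point we take $Z_B=\dim$, and recover $\HMF(W)$ with Toda's central charge.

\subsection{Results}
We first recall earlier work. Toda's conjecture holds for simple singularities by Takahashi \cite{Tak} and Kajiura--Saito--Takahashi \cite{KST}. The main theorem of \cite{Tod1} proves it when $n-4\le\sum a_i-d\le0$ and the hypersurface has no stacky point. Later results cover some cubics \cite{Tod2}, quintic threefolds \cite{OAI}, and Fano hypersurfaces of degrees $3$, $4$, $6$ \cite{Wu}. The closest work is by Aravena--Liu--Tevelev \cite{ALT}. They prove existence and uniqueness for all smooth projective hypersurfaces, and treat double covers of projective space, by restricting from Fermat polynomials. All of this concerns the case where $B$ is a point. At the other extreme $Y=B$, the problem is the existence of a stability condition on $D^b(B)$, which was solved by Li \cite{Li}.

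Our first theorem uses Li's result as an input.

\begin{thm}\label{thm:main}
For every hybrid model $(Y,W)$ of degree $d$, there is a Gepner type stability condition $\sigma_G$ on $\HMF(Y,W)$ with respect to $(\tau,2/d)$. It has the support property, and its central charge is \eqref{eq:ZG}, where $Z_B$ is the central charge of a stability condition on $D^b(B)$.
\end{thm}

Toda's conjecture is the case $\dim B=0$. For an example with $\dim B>0$, let $S=\Sym\vV$ with $\vV$ of rank $d$ in degree one, and let $W$ define a family $X\to B$ of Calabi--Yau hypersurfaces. Then $\HMF(Y,W)\cong D^b(X)$ by \cite[Section~3]{BDFIK}, and we obtain a Gepner point on the total space $X$.

The other two theorems concern the affine case. Put
\[
\delta_i=\max\Bigl\{0,\ \frac12-\frac{a_i}{d}\Bigr\}.
\]
Let $\rk E$ be the rank of $E^0\oplus E^1$ in a minimal representative of $E$. Let $m(E)$ be the \emph{mass} of $E$, the sum of $|Z_G|$ over its Harder--Narasimhan (HN) factors.

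\begin{thm}\label{thm:crit}
There are Gepner type stability conditions $\sigma_G=(Z_G,\pP_G)$ on the categories $\HMF(W)$, one for each weighted homogeneous polynomial $W$ of degree $d$, which are determined by the following recursion.
\begin{enumerate}
\item[(i)] If $n=0$, then $\tau^j(\C\to0\to\C(d))[k]$ is stable of phase $2j/d+k$.
\item[(ii)] Fix any variable $x_i$. Let $\eE_\phi\subset\HMF(W)$ consist of the objects whose restriction to $x_i=0$ lies in $\pP_G([\phi-\delta_i,\phi+\delta_i])$. Then $E\in\pP_G(\phi)$ if and only if $E\in\eE_\phi$, $Z_G(E)\in\R e^{\pi\ii\phi}$, and
\[
\operatorname{Im}\bigl(e^{-\pi\ii\phi}Z_G(F)\bigr)\le0
\]
for every distinguished triangle $F\to E\to G$ with $F,G\in\eE_\phi$.
\end{enumerate}
They also have the following properties.
\begin{enumerate}
\item[(iii)] Every object $E$ satisfies
\[
\prod_{a_i<d/2}\sin\frac{\pi a_i}{d}\cdot\rk E\le m(E)\le\rk E.
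\]
\item[(iv)] If all $a_i\le d/2$, every Gepner type stability condition with central charge $Z_G$ is an even shift of $\sigma_G$.
\end{enumerate}
\end{thm}

Condition (ii) is King's stability \cite{Kin} in the category $\eE_\phi$. When all $a_i\le d/2$, the lower bound in (iii) is attained by the Koszul factorization of the residue field. For smooth projective hypersurfaces, uniqueness is due to \cite{ALT}. We include (iv) to identify $\sigma_G$ with the earlier constructions.

\begin{thm}\label{thm:TS}
Let $W(x)$ and $W'(y)$ be weighted homogeneous of degree $d$ in disjoint sets of variables. If $E\in\HMF(W)$ and $F\in\HMF(W')$ are $\sigma_G$-semistable of phases $\phi$ and $\phi'$, then
\[
E\otimes_\C F\in\HMF(W+W')
\]
is $\sigma_G$-semistable of phase $\phi+\phi'$.

If $E$ and $F$ are stable, then $E\otimes_\C F$ is stable, except when $d$ is even, $\tau^{d/2}E\cong E[1]$ and $\tau^{d/2}F\cong F[1]$. In that case it is a direct sum of two stable objects.
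\end{thm}

Product stability conditions have been constructed when one factor is a curve \cite{Liu} or a quiver of type $A$ \cite{ALT}, and on $(\mathbb{P}^1)^n$ in \cite{Fan}. In Theorem~\ref{thm:TS} both factors may have arbitrary dimension.

The strategy is to add one variable at a time. A stability condition on a divisor predicts the phases of an object up to an error $\delta<1/2$. We produce approximate HN truncations by elementary modifications, in the manner of Langton \cite{Lan}, and make them exact by maximizing the imaginary part of the central charge. The argument tolerates a normal bundle that moves phases and masses slightly, which is why it works over a base. For Theorem~\ref{thm:TS} we shear the stability condition on one factor. The mass of a product is then a bounded convex function on $\R$, hence constant, and this controls its HN factors.

\subsection{Future directions}
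We do not treat $\C^*$-actions with negative weights. Some hypothesis is needed there: for $Y=\C$ of weight $-1$ and $W=0$, we have $\Hom(\oO,\oO[-2k])\ne0$ for all $k\ge0$, so there is no bounded t-structure. We do not know whether properness of the critical locus suffices. We also leave open the analogue of Theorem~\ref{thm:TS} over bases of positive dimension.

\subsection{Plan of the paper}
Section~\ref{sec:pre} collects facts on stability conditions and factorizations. Section~\ref{sec:ext} proves an extension theorem for abstract triangulated categories. Theorems~\ref{thm:main} and \ref{thm:crit} are proved in Section~\ref{sec:const}, and Theorem~\ref{thm:TS} in Section~\ref{sec:TS}.

\section{Stability conditions and graded matrix factorizations}\label{sec:pre}

\subsection{Definitions}
We follow \cite{Bri}. All triangles are distinguished, and $\fib(u)=\Cone(u)[-1]$. For a stability condition $\sigma=(Z,\pP)$, we write $\phi^\pm(E)$ for the extreme HN phases, with $\phi^\pm(0)=\mp\infty$, and $E_{>\phi}\to E\to E_{\le\phi}$ for the HN truncation.

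Stability conditions are required to have the \emph{support property}: $Z$ factors through a homomorphism $v$ to a lattice of finite rank, and $\|v(E)\|\le C\,m(E)$ for a constant $C$. Thus $Z$ takes finitely many values on objects of bounded mass, and the masses of nonzero objects are bounded away from zero.

Put
\[
\rho_\phi+\ii\,\theta_\phi=e^{-\pi\ii\phi}Z,\qquad c_\phi(E)=\theta_\phi(E_{>\phi}),
\]
with $\rho_\phi$ and $\theta_\phi$ real. If $E\in\pP((\phi-1,\phi])$, then $\theta_\phi(E)\le0$, with equality only when $E\in\pP(\phi)$. For $\delta<1/2$ we have
\begin{equation}\label{eq:rho}
\cos(\pi\delta)\,m(E)\le\rho_\phi(E)\le m(E)\quad\text{if }E\in\pP([\phi-\delta,\phi+\delta]).
\end{equation}
The distance $d(\pP,\pP')$ of two slicings is the supremum of $|\phi^\pm(E)-\phi'^\pm(E)|$ over $E\ne0$. It is at most $\eta$ if and only if $\pP'(\phi)\subset\pP([\phi-\eta,\phi+\eta])$ for all $\phi$ \cite[Lemma~6.1]{Bri}. We say that $\sigma'$ is \emph{$\epsilon$-close} to $\sigma$ if
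\[
d(\pP,\pP')\le\epsilon,\qquad |Z'(E)-Z(E)|\le\epsilon\,m(E)\ \text{ for all }E.
\]

The subadditivity of mass in the next lemma is due to Ikeda \cite{Ike}.

\begin{lem}\label{lem:mass}
For a triangle $F\to E\to G$, we have $c_\phi(E)\le c_\phi(F)+c_\phi(G)$ and $m(E)\le m(F)+m(G)$. The second inequality is strict if $F$ and $G$ are semistable of phases $\phi_1<\phi_2$ and the triangle does not split.
\end{lem}
\begin{proof}
Take cohomology for the heart $\pP((\phi,\phi+1])$, and let $I$ be the image of $H^0(G)\to H^1(F)$. The long exact sequence gives
\[
c_\phi(F)+c_\phi(G)-c_\phi(E)=\theta_\phi(I)\ge0.
\]
The inequality for $m$ follows from the identity
\begin{equation}\label{eq:int}
m(E)=\rho_t(E)+\pi\int_t^\infty c_\phi(E)\,d\phi\qquad(t<\phi^-(E)),
\end{equation}
which is checked on each HN factor. In the last case $\phi_2\le\phi_1+1$. For $\phi\in(\phi_1,\phi_2)$, the object $I$ is then nonzero with phases in $[\phi_2,\phi_1+1]$, so $\theta_\phi(I)>0$.
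\end{proof}

We also need a quantitative form of \cite[Lemma~6.4]{Bri}.

\begin{lem}\label{lem:close}
Let $0<\eta<1/2$ and $0\le\epsilon<\sin\pi\eta$. If $d(\pP,\pP')\le1-\eta$ and $|Z'-Z|\le\epsilon\,m$, then $d(\pP,\pP')\le\eta$. In particular, $d(\pP,\pP')<1$ and $Z=Z'$ imply $\sigma=\sigma'$.
\end{lem}
\begin{proof}
Let $E\in\pP'(\phi)$, and let $F\to E\to G$ be its $\sigma$-truncation at $\phi+\eta$. Since $F\in\pP((\phi+\eta,\phi+1-\eta])$, we have $\theta_\phi(F)\ge m(F)\sin\pi\eta$. On the other hand $G[-1]\in\pP'(\le\phi)$, so $F\in\pP'((\phi-1,\phi])$ and $\theta'_\phi(F)\le0$. Hence $F=0$. The lower bound is symmetric.
\end{proof}

\subsection{Triangulated categories of graded factorizations}\label{ss:MF}
Section~\ref{sec:TS} requires a slightly more general grading. Let $\Gamma$ be a finitely generated abelian group of rank one and $w\in\Gamma$ an element of infinite order. Let $\gamma\mapsto|\gamma|$ be the homomorphism $\Gamma\to\mathbb{Q}$ with $|w|=2$. In Definition~\ref{def:model} we allow $S$ to be $\Gamma$-graded, with variables of degrees $\gamma$ satisfying $|\gamma|>0$ and with $W$ of degree $w$. The main case is $(\Gamma,w)=(\Z,d)$.

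A factorization is a sequence of maps $\partial\colon E^i\to E^{i+1}$ of coherent graded $S$-modules, periodic in the sense that $E^{\bullet+2}=E^\bullet(w)$, with $\partial^2=W$. The category $\HMF(Y,W)$ is the quotient of their homotopy category by the thick subcategory generated by totalizations of short exact sequences. We use the following standard facts \cite{BFK,EP,Shi}. Every object has a locally free representative. If $E$ is locally free, then
\begin{equation}\label{eq:hom}
\Hom(E,G)=\mathbb{H}^0\bigl(B,\sHom_S(E,G)_0\bigr),
\end{equation}
where $\sHom_S(E,G)_0$ is the complex of sheaves of periodic maps of internal degree zero. Derived pull-backs, push-forwards along closed embeddings, and tensor products with $D^b(B)$ are defined as usual.

Following Walcher's R-grading \cite{Wal}, we give a section of $E^i$ of degree $\gamma$ the \emph{charge} $-i-|\gamma|$. Then $\partial$ lowers charges by one, and multiplication by a variable lowers them as well. The functors $[1]$ and $(\gamma)$ raise charges by $1$ and $|\gamma|$. For $Y=B$ there is an orthogonal decomposition
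\begin{equation}\label{eq:base}
\HMF(B,0)=\bigoplus_{\gamma\in\Gamma/\Z w}D^b(B)(\gamma).
\end{equation}
The \emph{R-charges} of $E\in\HMF(Y,W)$ are the charges of the nonzero cohomology sheaves of the derived restriction $E|_B$. We write $q^\pm(E)$ for the extreme ones, with $q^\pm=\mp\infty$ if there are none.

\begin{lem}\label{lem:gap}
\begin{enumerate}
\item[(i)] Suppose that $E$ has no R-charge in $[t-\dim B-1,t+1]$. Then there is a triangle $F\to E\to G$ such that the R-charges of $F$ (resp.\ $G$) are those of $E$ above (resp.\ below) $t$.
\item[(ii)] For each $E$ there is $t$ such that $\Hom(E,G)=0$ whenever $q^+(G)<t$.
\item[(iii)] If all nonzero homogeneous sections of a factorization $G$ have charge at most $t$, then $q^+(G)\le t+\dim Y$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Take $E$ locally free. Let $F\subset E$ be the subfactorization generated by the local sections of charge $>t$ and their images under $\partial$, and put $G=E/F$.

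Over the local ring of a point $b\in B$, the factorization $E$ is a direct sum of trivial factorizations, each with a basis $u,\partial u$, and a free factorization $E_{\min}$ whose differential vanishes at $b\in B\subset Y$. The charges of the generators of $E_{\min}$ are those of the cohomology of the derived fibre of $E|_B$ at $b$. Each exceeds an R-charge of $E$ by an amount in $[0,\dim B]$, so none lies in $[t-1,t+1]$. Hence $F$ is locally spanned by the generators of $E_{\min}$ of charge $>t$ and the trivial summands with $u$ of charge $>t$. So $F$ and $G$ are locally free and have the stated R-charges.

(ii) Take $E$ and $G$ locally free, and let $t'$ be less than the charges of all local generators of $E$. Suppose $q^+(G)<t'-\dim B-1$. The construction in (i) gives $G'\subset G$ which is locally a sum of trivial factorizations, such that $G/G'$ has only sections of charge $\le t'$. The complex $\sHom_S(E,G')_0$ is acyclic, and $\sHom_S(E,G/G')_0$ vanishes in degrees $\le0$. Now apply \eqref{eq:hom}.

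(iii) Choose vector bundles on $B$ surjecting onto finitely many graded pieces that generate $G$. They freely generate a locally free factorization which surjects onto $G$ and has only sections of charge $\le t$. Repeat this with the kernel. After $\dim Y$ steps the kernel is locally free. The totalization of the resulting resolution has only sections of charge $\le t+\dim Y$.
\end{proof}

We call a stability condition on $\HMF(Y,W)$ \emph{bounded} if $|\phi^\pm(E)-q^\pm(E)|$ is bounded over all $E\ne0$.

\subsection{Stability conditions on the base}
The following is a consequence of Li's construction.

\begin{prop}\label{prop:Li}
Let $H$ be a very ample line bundle on $B$, and $\epsilon>0$. There is a stability condition $\sigma_B$ on $D^b(B)$ such that $\sigma_B\otimes H$ and $\sigma_B\otimes H^{-1}$ are $\epsilon$-close to $\sigma_B$. Its slicing is at finite distance from the slicing which puts coherent sheaves in phase $0$.
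\end{prop}
\begin{proof}
Let $\iota\colon B\to\mathbb{P}^N$ be the embedding given by $H$. Let $C$ be an elliptic curve, $\Theta$ the product principal polarization of $C^N$, and $f\colon C^N\to\mathbb{P}^N$ the quotient by $(\Z/2)^N\rtimes\mathfrak{S}_N$. Then $f^*\oO(1)$ is numerically equivalent to $2\Theta$.

Say that a stability condition is \emph{induced} by a functor if its central charge is pulled back, and an object is semistable of phase $\phi$ exactly when its image is. The following facts are in \cite[Sections~5 and 6]{Li}, which builds on \cite{Liu}.
\begin{itemize}
\item For rational $a>0$ and $b$ there is a stability condition $\sigma^{a,b}$ on $C^N$ with central charge $-\int e^{-(b+\ii a)\Theta}\mathrm{ch}$. It is continuous in $b$, and a line bundle of class $\Theta$ takes it to $\sigma^{a,b+1}$.
\item Push-forward along multiplication by $k$ induces $\sigma^{k^2a,k^2b}$ from $\sigma^{a,b}$.
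\item For arbitrarily large $k$, the functor $f^*\iota_*$ induces a stability condition $\sigma_B$ from $\sigma^{k^2,0}$.
\end{itemize}
So one functor induces $\sigma_B$ from $\sigma^{1,0}$ and $\sigma_B\otimes H^{\pm1}$ from $\sigma^{1,\pm2/k^2}$. It preserves HN filtrations and masses. By continuity and the support property, $\sigma^{1,\pm2/k^2}$ is $\epsilon$-close to $\sigma^{1,0}$ for large $k$. This proves the first claim.

Let $F$ be semistable of phase $\phi$, and $-N\le l\le0$. If $\Hom(H^{-l},F[i])\ne0$, then $\phi+i$ is bounded below independently of $F$, and by Serre duality it is bounded above. Beilinson's resolution of $\iota_*F$ then bounds $|\phi+i|$ for the nonzero cohomology sheaves $\mathcal{H}^i(F)$.
\end{proof}

\section{T-structures and extension of stability conditions}\label{sec:ext}

Throughout this section $r\colon\dD\to\dD_0$ is an exact functor, $\sigma_0=(Z_0,\pP_0)$ is a stability condition on $\dD_0$, and $0\le\delta<1/2$. For $E\in\dD$ we put $Z(E)=Z_0(rE)$ and $\psi^\pm(E)=\phi^\pm(rE)$. The subcategories
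\[
U_\phi=\{\psi^-\ge\phi-\delta\},\qquad V_\phi=\{\psi^+\le\phi+\delta\},\qquad\eE_\phi=U_\phi\cap V_\phi
\]
of $\dD$ are closed under extensions. We consider the condition
\begin{enumerate}
\item[(A)] $\Hom(E,G)=0$ whenever $\psi^-(E)>\psi^+(G)$.
\end{enumerate}
It implies that $rE=0$ only if $E=0$. Hence $\rho_\phi>0$ on nonzero objects of $\eE_\phi$.

\subsection{Uniqueness of extensions}
\begin{defi}
A \emph{$\delta$-extension} of $\sigma_0$ is a pair $\sigma=(Z,\pP)$, where $\pP$ is a slicing of $\dD$ compatible with $Z=Z_0\circ r$, such that $\pP(\phi)\subset\eE_\phi$ for all $\phi$.
\end{defi}

\begin{lem}\label{lem:ext}
Assume \textup{(A)}, and let $\sigma$ be a $\delta$-extension of $\sigma_0$.
\begin{enumerate}
\item[(i)] We have $|\phi^\pm(E)-\psi^\pm(E)|\le\delta$ for $E\ne0$.
\item[(ii)] An object $E$ lies in $\pP(\phi)$ if and only if $E\in\eE_\phi$, $\theta_\phi(E)=0$, and $\theta_\phi(F)\le0$ for all triangles $F\to E\to G$ in $\eE_\phi$. In particular $\sigma$ is unique.
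\item[(iii)] We have $\cos(\pi\delta)\,m(rE)\le m(E)\le m(rE)$. In particular $\sigma$ has the support property.
\item[(iv)] For every $\eta>0$ there is $\epsilon>0$, depending only on $\eta$ and $\delta$, with the following property. If $\sigma_0'$ satisfies \textup{(A)} and is $\epsilon$-close to $\sigma_0$, then a $\delta$-extension of $\sigma_0'$ is $\eta$-close to $\sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Clearly $\psi^+(E)\le\phi^+(E)+\delta$. The first HN factor $E_1$ maps nontrivially to $E$, so (A) gives $\phi^+(E)-\delta\le\psi^-(E_1)\le\psi^+(E)$. The case of $\phi^-$ is dual.

(ii) By (i), $\eE_\phi\subset\pP((\phi-1,\phi+1))$. If $E\in\pP(\phi)$, the triangle $G[-1]\to F\to E$ gives $F\in\pP((\phi-1,\phi])$, so $\theta_\phi(F)\le0$.

Conversely, let $E$ satisfy the conditions, and put $F=E_{>\phi}\in U_\phi$ and $G=E_{\le\phi}\in V_\phi$. Rotating the triangle shows that both lie in $\eE_\phi$. Since $F\in\pP((\phi,\phi+1))$ and $\theta_\phi(F)\le0$, we get $F=0$. Then $\theta_\phi(E)=0$ gives $E\in\pP(\phi)$.

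(iii) The first inequality follows from \eqref{eq:rho} for semistable $E$, and then from Lemma~\ref{lem:mass} in general. For the second, take $F=E_{>\phi}$ and $G=E_{\le\phi}$. Then
\[
c_\phi(E)=\theta_\phi(rF)\le c_\phi(rF)\le c_\phi(rG[-1])+c_\phi(rE)=c_\phi(rE),
\]
and we apply \eqref{eq:int}.

(iv) By (i) and (iii), $d(\pP,\pP')\le2\delta+\epsilon$ and $|Z'-Z|\le\epsilon\,m/\cos\pi\delta$. We may assume $\eta<1/2-\delta$. Then Lemma~\ref{lem:close} applies for small $\epsilon$.
\end{proof}

\begin{rmk}\label{rmk:gep}
Suppose that $r$ intertwines an autoequivalence $\Phi$ of $\dD$ with an autoequivalence $\Phi_0$ of $\dD_0$, and that $\Phi_0$ \emph{rotates $\sigma_0$ by $s$}, meaning $\Phi_0\pP_0(\phi)=\pP_0(\phi+s)$ and $Z_0\Phi_0=e^{\pi\ii s}Z_0$. By uniqueness, $\Phi$ rotates $\sigma$ by $s$.
\end{rmk}

\subsection{Construction of t-structures}
A \emph{$\phi$-cut} of $E$ is a triangle $F\to E\to G$ with $F\in U_\phi$ and $G\in V_\phi$. Our second condition is the following.
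\begin{enumerate}
\item[(B)] Every $E$ has a $\phi$-cut for every $\phi$. If $\psi^+(E)\le\phi+1$, there is one with $\theta_\phi(F)\ge0$. If $\psi^-(E)\ge\phi-1$, there is one with $\theta_\phi(G)\le0$.
\end{enumerate}

\begin{prop}\label{prop:exist}
If \textup{(A)} and \textup{(B)} hold, then $\sigma_0$ has a $\delta$-extension.
\end{prop}
\begin{proof}
Writing cuts as $F\to E\to G$, define
\begin{align*}
\tT_\phi&=\{E\in U_\phi:\theta_\phi(G)>0\text{ for every $\phi$-cut with }G\ne0\},\\
\fF_\phi&=\{E\in V_\phi:\theta_\phi(F)\le0\text{ for every $\phi$-cut}\}.
\end{align*}

\emph{Step 1. For fixed $E$, the numbers $Z(F)$, over all $\phi$ and all $\phi$-cuts, form a finite set.}

For a $\phi$-cut we have
\[
(rF)_{>\phi+\delta}\cong(rE)_{>\phi+\delta},\qquad (rG)_{<\phi-\delta}\cong(rE)_{<\phi-\delta}.
\]
The remaining parts of $rF$ and $rG$ have phases in $[\phi-\delta,\phi+\delta]$. Their classes add up to the class of the part of $rE$ with phases in that interval. So \eqref{eq:rho} gives $m(rF)\le(1+1/\cos\pi\delta)\,m(rE)$, and the support property applies.

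\emph{Step 2. Every $E$ has a $\phi$-cut with $F\in\tT_\phi$ and $G\in\fF_\phi$.}

Among the cuts maximizing $\theta_\phi(F)$, choose one minimizing $\rho_\phi(F)$. If $F'\to F\to F''$ is a cut, then $F''\in\eE_\phi$, and $F'\to E$ defines a cut of $E$. Hence $\theta_\phi(F'')\ge0$, and equality forces $\rho_\phi(F'')\le0$, that is, $F''=0$. If $G'\to G\to G''$ is a cut, then $E\to G''$ defines a cut of $E$. Hence $\theta_\phi(G')\le0$.

\emph{Step 3. The following inequalities hold.}
\begin{enumerate}
\item[(a)] \emph{Let $K\to E\xrightarrow{u}I$ be a triangle with $E\in\tT_\phi$, $I\in V_\phi$, $\psi^-(K)\ge\phi-1$ and $u\ne0$. Then $\theta_\phi(I)>0$.}
\item[(b)] \emph{Let $I\to E\to K$ be a triangle with $E\in\fF_\phi$, $I\in U_\phi$ and $\psi^+(K)\le\phi+1$. Then $\theta_\phi(I)\le0$.}
\end{enumerate}

For (a), take a cut $K'\to K\to K''$ with $\theta_\phi(K'')\le0$. The object $G=\Cone(K'\to E)$ fits into a triangle $K''\to G\to I$, so $K'\to E\to G$ is a cut. Since $u$ factors through $G$, we have $G\ne0$. Thus $\theta_\phi(I)\ge\theta_\phi(G)>0$.

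For (b), take a cut of $K$ with $\theta_\phi(K')\ge0$. The object $F=\fib(E\to K'')$ fits into a triangle $I\to F\to K'$, so $F\to E\to K''$ is a cut. Thus $\theta_\phi(I)\le\theta_\phi(F)\le0$.

\emph{Step 4. The pairs $(\tT_\phi,\fF_\phi)$ are t-structures, and $\tT_{\phi'}\subset\tT_\phi$ for $\phi<\phi'$.}

Let $u\colon E\to E'$ be nonzero, with $E\in\tT_\phi$ and $E'\in\fF_\phi$. Take a $(\phi+\frac12)$-cut $C'\to\Cone(u)\to C''$. Then $\psi^-(C')>\phi$ and $\psi^+(C'')<\phi+1$. The map $u$ factors through $I=\fib(E'\to C'')$, and there are triangles
\[
C'[-1]\to E\to I,\qquad I\to E'\to C''.
\]
They show that $I\in\eE_\phi$. Now (a) and (b) contradict each other. So $\Hom(\tT_\phi,\fF_\phi)=0$.

For the inclusion we may assume $\phi'\le\phi+\frac12$. Let $E\in\tT_{\phi'}$, and let $F\to E\to G$ be a $\phi$-cut with $G\ne0$. Then $G\in\eE_\phi$. The map $E\to G$ is nonzero, since otherwise $G[-1]$ would be a summand of $F\in U_\phi$. By (a) at $\phi'$, we have $\theta_{\phi'}(G)>0$. The phase of $Z(G)$ lies in $[\phi-\delta,\phi+\delta]$, so it exceeds $\phi'$, and $\theta_\phi(G)>0$. Hence $E\in\tT_\phi$.

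In particular $\tT_\phi[1]=\tT_{\phi+1}\subset\tT_\phi$. Together with Step~2 this gives $\fF_\phi=\tT_\phi^\perp$, and the claim follows.

\emph{Step 5. The slicing.} Put
\[
\pP(\phi)=\bigcap_{\phi'<\phi}\tT_{\phi'}\cap\bigcap_{\phi'>\phi}\fF_{\phi'}\ \subset\ \eE_\phi.
\]
The axioms on shifts and on the vanishing of morphisms are clear.

Let $E^\phi\to E$ be the truncation of $E$ in $\tT_\phi$. By (A), it is $0$ for $\phi\gg0$ and $E$ for $\phi\ll0$. For $\phi<\phi'$, the cone of $E^{\phi'}\to E^\phi$ lies in $\tT_\phi\cap\fF_{\phi'}\subset U_\phi\cap V_{\phi'}$. Consider an interval of length less than $1-2\delta$ with midpoint $t$. On it, $\phi\mapsto\rho_t(E^\phi)$ is non-increasing, and it takes equal values at $\phi$ and $\phi'$ only if this cone vanishes. By Step~1, $E^\phi$ therefore changes at only finitely many real numbers. The cone across such a number $\phi$ lies in $\pP(\phi)$. This gives the HN filtration of $E$.

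Finally let $0\ne E\in\pP(\phi)$. For $\phi'$ slightly below $\phi$, condition (B) gives a $\phi'$-cut with $\theta_{\phi'}(F)\ge0$. Also $\theta_{\phi'}(G)\ge0$, because $E\in\tT_{\phi'}$. So $\theta_{\phi'}(E)\ge0$. Likewise $\theta_{\phi'}(E)\le0$ for $\phi'$ slightly above $\phi$. Hence $\theta_\phi(E)=0$, while $\rho_\phi(E)>0$.
\end{proof}

\subsection{Elementary modifications}
We verify (B) under three hypotheses modelled on restriction to a divisor.
\begin{enumerate}
\item[(C1)] There is $M>0$ with the following property. If $rE$ has no HN phase in $[t-M,t+M]$, there is a triangle $F\to E\to G$ with $\psi^-(F)>t>\psi^+(G)$.
\item[(C2)] The functor $r$ has a left adjoint $\ell$ and a right adjoint $j$. There is an autoequivalence $T$ of $\dD_0$ such that the unit and counit fit into triangles
\[
Q\to r\ell Q\to TQ[-1],\qquad T^{-1}Q[1]\to rjQ\to Q.
\]
\item[(C3)] There are $s\ge1-2\delta$ and $\lambda\ge1$ such that, for all $\psi$ and $Q\in\pP_0(\psi)$,
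\[
\phi^-(TQ)\ge\psi+s,\quad\phi^+(T^{-1}Q)\le\psi-s,\quad m(T^{\pm1}Q)\le\lambda\,m(Q).
\]
Moreover, either $\delta+s\ge1$ or $\lambda\sin\pi(\delta+s)\le\sin\pi\delta$.
\end{enumerate}

\begin{prop}\label{prop:modif}
Conditions \textup{(C1)}--\textup{(C3)} imply \textup{(B)}.
\end{prop}
\begin{proof}
After a rotation we may assume $\phi=0$. The hypotheses are unchanged on passing to the opposite categories, negating phases, and exchanging $\ell$ with $j$ and $T$ with $T^{-1}$. So it suffices to prove the first two assertions of (B).

Put $G_0=E$, and define inductively
\[
Q_k=(rG_k)_{>\delta},\qquad L_k=(rG_k)_{\le\delta},\qquad G_{k+1}=\Cone(\ell Q_k\to G_k).
\]
The octahedral axiom for $Q_k\to r\ell Q_k\to rG_k$ gives a triangle
\begin{equation}\label{eq:mod}
L_k\to rG_{k+1}\to TQ_k.
\end{equation}
Let $N_k$ be the fibre of the composite $L_k\to rG_{k+1}\to L_{k+1}$. A second octahedron gives a triangle $N_k\to Q_{k+1}\to TQ_k$. Since $\delta+s-1\ge-\delta$, these two descriptions show that $N_k\in\pP_0((-\delta,\delta])$.

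It follows that $L_k$ and $L_{k+1}$ have the same part of phases $\le-\delta$. Therefore
\[
0\le\rho_0\bigl((L_{k+1})_{>-\delta}\bigr)=\rho_0\bigl((L_k)_{>-\delta}\bigr)-\rho_0(N_k).
\]
By \eqref{eq:rho} and the support property, $N_k=0$ for large $k$. From then on $Q_{k+1}\cong TQ_k$, so $\phi^-(Q_k)\to\infty$.

For large $k$, condition (C1) now gives a triangle $G'\to G_k\to G$ with $rG'\cong Q_k$ and $rG\cong L_k$. The object $F=\fib(E\to G)$ is an iterated extension of $\ell Q_0,\dots,\ell Q_{k-1},G'$, all of which lie in $U_0$. So $F\to E\to G$ is a cut.

To estimate $\theta_0(F)$, consider the function
\[
f(Q)=\theta_0(Q_{\le1})=\theta_0(Q)+c_1(Q)
\]
on $\dD_0$. It is subadditive by Lemma~\ref{lem:mass}. We claim that
\begin{equation}\label{eq:lyap}
f(TQ)\le f(Q)\quad\text{for }Q\in\pP_0(>\delta).
\end{equation}
By subadditivity we may assume that $Q$ is semistable of phase $\psi>\delta$. If $\psi+s\ge1$, then $f(TQ)=0\le f(Q)$. Otherwise $\delta+s<1$, so $\delta>0$, and $1/2<\psi+s<1$. In this case
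\[
f(TQ)\le\lambda\,m(Q)\sin\pi(\psi+s)\le m(Q)\sin\pi\psi=f(Q).
\]
The middle inequality holds by (C3), because the ratio
\[
\frac{\sin\pi(\psi+s)}{\sin\pi\psi}=\cos\pi s+\sin\pi s\cot\pi\psi
\]
decreases in $\psi$. This proves \eqref{eq:lyap}.

By \eqref{eq:mod} and \eqref{eq:lyap}, we have $f(rG_{k+1})\le f(L_k)+f(Q_k)=f(rG_k)$. For large $k$ we have $f(rG_k)=\theta_0(L_k)=\theta_0(G)$. If $\psi^+(E)\le1$, it follows that $\theta_0(G)\le f(rE)=\theta_0(E)$. Hence $\theta_0(F)\ge0$.
\end{proof}

\section{Construction of Gepner type stability conditions}\label{sec:const}

We apply Section~\ref{sec:ext} to the pull-back
\[
r\colon\dD=\HMF(Y,W)\longrightarrow\dD_0=\HMF(Y_0,W_0)
\]
along a graded morphism $Y_0\to Y$ over $B$, where $W_0$ is the pull-back of $W$. Such a functor preserves R-charges. So if $\sigma_0$ is bounded, Lemma~\ref{lem:gap}(i) gives (C1), and Lemma~\ref{lem:gap}(ii) gives
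\begin{equation}\label{eq:van}
\Hom(E,G)=0\quad\text{for fixed $E$ and }\psi^+(G)\ll0.
\end{equation}
Under (A), a $\delta$-extension of $\sigma_0$ is again bounded, by Lemma~\ref{lem:ext}(i).

\subsection{Adding a variable}
Suppose that $S=\overline S\otimes\Sym\nN$, where the line bundle $\nN$ on $B$ is placed in degree $\alpha$. Let $Y_0=\Spec_B\overline S$ be the divisor on which the new variable $x$ vanishes, and put $TE=E\otimes\nN^{-1}(\alpha)$.

\begin{prop}\label{prop:div}
If $\sigma_0$ is bounded and $T$ satisfies \textup{(C3)}, then \textup{(A)} holds and $\sigma_0$ has a $\delta$-extension.
\end{prop}
\begin{proof}
Let $j$ be the push-forward from $Y_0$. There is a triangle
\begin{equation}\label{eq:x}
T^{-1}G\xrightarrow{x}G\to jrG.
\end{equation}
If $\psi^-(E)>\psi^+(G)$, then $\Hom(E,jrT^{-k}G)=\Hom(rE,T^{-k}rG)=0$ for all $k\ge0$. So every morphism $E\to G$ factors through all $T^{-k}G$, and it vanishes by \eqref{eq:van}. This is (A).

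Write $W=W_0+xW_1$. The object $jQ$ is represented by the tensor product of $S\otimes_{\overline S}Q$ with the Koszul factorization $(x,W_1)$. Setting $x=0$ gives the second triangle of (C2). The duality $E^\vee=\sHom_S(E,S)$ changes the sign of the potential and commutes with $r$. Hence $\ell Q=(j(Q^\vee))^\vee$ is a left adjoint of $r$, and the first triangle of (C2) is dual to the second. Now Propositions~\ref{prop:modif} and \ref{prop:exist} apply.
\end{proof}

\subsection{Descent along an affine bundle}
A hybrid model need not be built from line bundles. We reduce to that case by a descent argument, in the spirit of Polishchuk's induced t-structures \cite{Pol}.

Let $0\to\vV\to\vV'\to\kK\to0$ be an exact sequence of vector bundles on $B$, and $\vV\to S_\alpha$ a homomorphism with $|\alpha|>0$. Place $\vV'$ in degree $\alpha$, and put
\[
S'=S\otimes_{\Sym\vV}\Sym\vV',\qquad Y_0=\Spec_BS'.
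\]
Locally $S'$ is a polynomial algebra over $S$, so $r=S'\otimes_S-$ need not be derived.

\begin{prop}\label{prop:desc}
Suppose that $\sigma_0$ is bounded, and that tensoring with $\kK(-\alpha)$ does not increase $\phi^+$. Then \textup{(A)} holds and $\sigma_0$ has a $0$-extension.
\end{prop}
\begin{proof}
Put $\kK_i=(\Sym^i\kK)(-i\alpha)$. This is a summand of a tensor power of $\kK(-\alpha)$, so tensoring with it does not increase $\phi^+$ either.

The $S$-module $S'$ has an exhaustive filtration $S=S'_{(0)}\subset S'_{(1)}\subset\cdots$ with quotients $S\otimes\kK_i$. By \eqref{eq:hom},
\[
\Hom(rE,rG)=\varinjlim\Hom(E,G\otimes_SS'_{(i)}).
\]
If $\psi^-(E)>\psi^+(G)$, this group vanishes. So any morphism $E\to G$ factors through $G_1=G\otimes_S(S'_{(i)}/S)[-1]$ for some $i$, and $\psi^+(G_1)\le\psi^+(G)-1$. Iterating and using \eqref{eq:van}, we obtain (A).

For $\delta=0$ the inequalities in (B) hold for any cut, so we need only construct a $\phi$-cut of $E$. Put $Q=(rE)_{>\phi}$ and $L=(rE)_{\le\phi}$. We may assume $L\ne0$, and we represent $E$ and $L$ by locally free factorizations.

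Let $J\subset L$ be the $S$-subfactorization generated by the sections of charge $>t$. It is coherent over $S$, and these subfactorizations exhaust $L$ as $t\to-\infty$. By \eqref{eq:hom}, for $t\ll0$ the map $rE\to L$ is a composite $rE\to rJ\to L$ coming from a morphism $E\to J$. We claim that $K=\fib(rJ\to L)$ satisfies
\begin{equation}\label{eq:K}
\phi^+(K)\le\phi^+(L)\qquad(t\ll0).
\end{equation}

Let $I\subset S'\otimes_SS'$ be the ideal of the diagonal, and put
\[
\overline L=(S'\otimes_SL)/I^N(S'\otimes_SL).
\]
This is a coherent factorization over the left factor $S'$, filtered by the $L\otimes\kK_i$ for $0\le i<N$. Therefore $\fib(\overline L\to L)$ has phases at most $\phi^+(L)$. For $N$ large depending on $t$, the map $rJ\to\overline L$ is bijective on sections of charge $>t$. Apply Lemma~\ref{lem:gap}(iii) to its kernel and cokernel. Since $\sigma_0$ is bounded, the fibre of this map has phases at most $t+C$, with $C$ independent of $t$ and $N$. This proves \eqref{eq:K}.

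In particular $J\in V_\phi$. The object $E_1=\fib(E\to J)$ has a triangle $rE_1\to Q\to K$, whose second map is zero. Hence $rE_1\cong Q\oplus L_1$ with $\phi^+(L_1)\le\phi-1$. Repeating the construction, we get $E_k\to E$ with cone in $V_\phi$, such that $rE_k\cong Q\oplus L_k$ and $\phi^+(L_k)\le\phi-k$. For large $k$, (C1) gives a triangle $F\to E_k\to G$ with $rF\cong Q$ and $rG\cong L_k$. Then $F\to E$ defines a $\phi$-cut, and Proposition~\ref{prop:exist} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\vV_a=(S_{>0}/S_{>0}^2)_a$. These are vector bundles on $B$, and only finitely many are nonzero. Choose a very ample $H$ such that each $\vV_a^\vee\otimes H$ is globally generated and $\Ext^1(\vV_a,H^k)=0$ for all $k\ge1$. Then $\vV_a$ is a subbundle of a direct sum $\vV_a'$ of copies of $H$.

We define algebras $S=S^{(0)}\subset S^{(1)}\subset\cdots$ as in Definition~\ref{def:model}, with two properties. The subalgebra of $S^{(a)}$ generated in degrees $\le a$ is $\Sym(\vV'_1\oplus\dots\oplus\vV'_a)$, and the bundle of indecomposables of $S^{(a)}$ in each degree $c>a$ is $\vV_c$. Given $S^{(a-1)}$, the kernel of $S^{(a-1)}_a\to\vV_a$ is a sum of positive powers of $H$, so this surjection splits. We choose a splitting and put
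\[
S^{(a)}=S^{(a-1)}\otimes_{\Sym\vV_a}\Sym\vV_a'.
\]
The sequence ends with $\Sym(\bigoplus\vV_a')$. So we can pass from $B$ to $Y$ in finitely many steps. We first add variables with $\nN=H$ as in Proposition~\ref{prop:div}, and then descend as in Proposition~\ref{prop:desc}.

Call a stability condition on one of the categories in this chain \emph{$\epsilon$-good} if it is bounded, of Gepner type, and its twists by $H^{\pm1}$ are $\epsilon$-close to it. Take $\sigma_B$ from Proposition~\ref{prop:Li}. On \eqref{eq:base}, declare $F(j)$ semistable of phase $\phi+2j/d$ and central charge $e^{2\pi\ii j/d}Z_B(F)$ whenever $F$ is $\sigma_B$-semistable of phase $\phi$. This gives $\epsilon$-good stability conditions on $\HMF(B,0)$ for every $\epsilon>0$.

By Remark~\ref{rmk:gep} and Lemma~\ref{lem:ext}(iv), for fixed $\delta$ the extension of an $\epsilon$-good stability condition is $\eta$-good, with $\eta\to0$ as $\epsilon\to0$. So it suffices to show that each step applies to every $\epsilon$-good stability condition once $\epsilon$ is small, with $\delta$ independent of $\epsilon$.

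Consider a step adding a variable of degree $a$. Put $s_0=2a/d$, and fix $\delta$ with $\max\{0,(1-s_0)/2\}<\delta<1/2$. If $Q$ is semistable of phase $\psi$, then $Q\otimes H^{\pm1}$ has phases within $\epsilon$ of $\psi$, and $|Z(Q\otimes H^{\pm1})|\le(1+\epsilon)m(Q)$. By \eqref{eq:rho}, the estimates in (C3) hold with
\[
s=s_0-\epsilon,\qquad\lambda=(1+\epsilon)/\cos\pi\epsilon.
\]
Since $\delta+s_0>1-\delta$ and $\delta>0$, the numerical conditions in (C3) hold for small $\epsilon$.

Now consider a descent step in degree $a$. Resolve $\kK^\vee$ by sums of powers of $H$, and keep the terms in degrees $-\dim B,\dots,0$. Since $\Ext^{\dim B+1}$ vanishes on $B$, the bundle $\kK^\vee$ is a summand of this complex in $D^b(B)$. So $\kK$ is a summand of a bounded complex in nonnegative degrees whose terms are sums of $H^k$, say with $|k|\le c$. Hence
\[
\phi^+(Q\otimes\kK(-a))\le\phi^+(Q)+c\epsilon-2a/d,
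\]
and Proposition~\ref{prop:desc} applies for small $\epsilon$.

All the functors $r$ commute with restriction to $B$, so the final central charge is \eqref{eq:ZG}. \qed

\subsection{Proof of Theorem~\ref{thm:crit}}\label{ss:affine}
Let $\dD_k$ be the category of graded matrix factorizations of $W(x_1,\dots,x_k,0,\dots,0)$ over $\C[x_1,\dots,x_k]$. The category $\dD_0$ is semisimple, and (i) defines a stability condition $\sigma_0$ on it.

Suppose that $\sigma_{k-1}$ is bounded and of Gepner type. Then (C3) holds for $T=\tau^{a_k}$ with $\delta=\delta_k$, $s=2a_k/d$ and $\lambda=1$, because either $\delta+s=1-\delta$ or $s\ge1$. Proposition~\ref{prop:div} gives a $\delta_k$-extension $\sigma_k=(Z_G,\pP_k)$, which is again bounded and of Gepner type. We put $\sigma_G=\sigma_n$.

Lemma~\ref{lem:ext} gives (ii) for $i=n$. It also gives (iii), since the mass of $E|_{x=0}$ is $\rk E$. It remains to prove (iv), and that $\sigma_G$ does not depend on the order of the variables.

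Let $J_k\colon\dD_k\to\dD_n$ be the push-forward, $R_k$ its left adjoint, and $\Delta_k=\sum_{i>k}\delta_i$. Suppose that $a_i\le d/2$ for $i>k$, and let $\sigma'=(Z_G,\pP')$ be of Gepner type on $\dD_n$. Koszul resolutions show that $Z_G\circ J_k$ is a positive multiple of $e^{\pi\ii\Delta_k}Z_G$. They also show that $J_kR_kX$ is an iterated extension of the objects $X(-\sum_{i\in I}a_i)[\#I]$ for $I\subset\{k+1,\dots,n\}$. Hence
\begin{equation}\label{eq:kos}
\phi'^-(J_kR_kX)\ge\phi'^-(X).
\end{equation}

\begin{lem}\label{lem:uniq}
Suppose that $a_i\le d/2$ for $i>l$. Then $\sigma'=\sigma_n$ if and only if $J_l\pP_l(\phi)\subset\pP'(\phi+\Delta_l)$ for all $\phi$.
\end{lem}
\begin{proof}
Let $(*_k)$ denote the stated inclusion with $k$ in place of $l$. Since $(*_n)$ means $\sigma'=\sigma_n$, it suffices to show that $(*_k)$ and $(*_{k-1})$ are equivalent for $k>l$. Put $\delta=\delta_k$, so that $T$ rotates by $1-2\delta$.

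Let $Q\in\pP_{k-1}(\phi-\delta)$. By (C2), $jQ\in\eE_\phi$ and $\theta_\phi(jQ)=0$. By adjunction, $\Hom(\pP_k(>\phi),jQ)=0$. Hence $jQ\in\pP_k(\phi)$, and $(*_k)$ implies $(*_{k-1})$.

Conversely, assume $(*_{k-1})$. Then $J_{k-1}$ preserves HN filtrations. For $0\ne E\in\dD_k$, put $\mu^\pm(E)=\phi'^\pm(J_kE)-\Delta_k$. Applying $J_k$ to \eqref{eq:x}, and comparing extreme phases in the rotations of this triangle, we get
\[
\mu^\pm(E)\le\psi^\pm(E)+\delta\le\mu^\pm(E)+2\delta.
\]
So $|\mu^\pm(E)-\phi^\pm(E)|\le2\delta<1$ by Lemma~\ref{lem:ext}(i).

We claim that $\mu^-(E)>\phi$ implies $E\in\pP_k(>\phi)$. Put $G=E_{\le\phi}$, and suppose $G\ne0$. Then $G\in\pP_k((\phi-1,\phi])$, so $\theta_\phi(G)\le0$. But $\mu^+(G)<\phi+1$, and the triangle $E\to G\to E_{>\phi}[1]$ gives $\mu^-(G)>\phi$. So $\theta_\phi(G)>0$, a contradiction.

By the claim and \eqref{eq:kos}, $R_k$ sends $\pP'(>\phi+\Delta_k)$ into $\pP_k(>\phi)$. For $E\in\pP_k(\phi)$, adjunction now gives $\mu^+(E)\le\phi$. Since $\mu^-(E)>\phi-1$ and $\theta_\phi(E)=0$, we obtain $J_kE\in\pP'(\phi+\Delta_k)$.
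\end{proof}

We can now change the order of the variables. Suppose that two consecutive variables are exchanged, and one of them has $\delta_i=0$. By Lemma~\ref{lem:ext}(i), the two results of adding both variables are at distance less than one. They agree by Lemma~\ref{lem:close}. So any order can be replaced by one in which the variables with $a_i>d/2$, say $l$ of them, come first in a fixed order. Two such orders give the same stability condition by Lemma~\ref{lem:uniq}. This proves (ii) for all $i$.

For (iv), write $\C$ for the simple object of phase $0$ in $\dD_0$. The object $J_0\C$ has nonzero central charge. Let $X\to J_0\C$ be its first $\sigma'$-HN factor. The adjoint map $R_0X\to\C$ is nonzero, hence split surjective. So $J_0\C$ is a summand of $J_0R_0X$, and it is $\sigma'$-semistable by \eqref{eq:kos}. Its phase is $\Delta_0$ modulo $2$. After an even shift of $\sigma'$, Lemma~\ref{lem:uniq} applies with $l=0$. \qed

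\begin{rmk}
If $W$ has an isolated singularity, the twists of $J_0\C$ generate $\HMF(W)$ up to summands \cite{BFK}. So for fixed $G$, the total dimension of $\Hom^*(E,G)$ is at most a constant times $\rk E$. By (iii), $\sigma_G$ then has the support property for the whole numerical Grothendieck group.
\end{rmk}

\section{Proof of Theorem~\ref{thm:TS}}\label{sec:TS}

\subsection{Reduction to a finer grading}
Let $\Gamma=\Z^2/\Z(d,-d)$ and $w=(d,0)$. Give $x_i$ the degree $(a_i,0)$ and $y_j$ the degree $(0,\deg y_j)$. We keep the notation $\dD_k,\sigma_k$ of Subsection~\ref{ss:affine}, and put $\cC=\HMF(W')$. Let $\widetilde\dD_k$ be the category of $\Gamma$-graded factorizations of $W(x_1,\dots,x_k,0,\dots,0)+W'$. The tensor product $\boxtimes\colon\dD_k\times\cC\to\widetilde\dD_k$ commutes with $r$ and $j$. The morphism complex between two products is the tensor product of the morphism complexes, so
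\begin{equation}\label{eq:kun}
\Hom(E\boxtimes F,E'\boxtimes F')=\bigoplus_{l\in\Z}\Hom(E,E'[l])\otimes\Hom(F,F'[-l]).
\end{equation}

Carry out the construction of Subsection~\ref{ss:affine} with this grading, adding first the $y_j$ and then the $x_i$. We get stability conditions $\widetilde\sigma_k=(\widetilde Z,\widetilde\pP_k)$ on $\widetilde\dD_k$. Each twist $(\gamma)$ rotates them by $|\gamma|$, and $\widetilde Z(E\boxtimes F)=Z_G(E)Z_G(F)$.

The sum map $p\colon\Gamma\to\Z$ defines a functor $p_*\colon\widetilde\dD_n\to\HMF(W+W')$ which coarsens the grading. It has a two-sided adjoint $p^*$, given by $(p^*G)_\gamma=G_{p(\gamma)}$. We have
\[
p_*(E\boxtimes F)=E\otimes_\C F,\qquad p^*p_*X=\bigoplus_{i=0}^{d-1}X(i,-i).
\]

\begin{lem}\label{lem:cover}
The functors $p_*$ and $p^*$ preserve semistability and phases.
\end{lem}
\begin{proof}
They commute with restriction to coordinate hyperplanes, and multiply central charges by $1$ and $d$. We use induction on the total number of variables, the case of no variables being clear. By induction both functors preserve the categories $\eE_\phi$.

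If $X$ is semistable of phase $\phi$, so is $p^*p_*X$. A triangle violating the criterion of Lemma~\ref{lem:ext}(ii) for $p_*X$ would give one for $p^*p_*X$. So $p_*X$ is semistable of phase $\phi$. The statement for $p^*$ follows from the two adjunctions.
\end{proof}

\subsection{Shearing the second factor}
Fix $\phi'\in\R$. For $b\in\R$, let $\sigma^b$ be the stability condition on $\cC$ with heart $\pP_G((\phi',\phi'+1])$ and central charge
\[
Z_G+b\,e^{\pi\ii\phi'}\theta_{\phi'}.
\]
It is obtained from $\sigma_G$ by a shear in $\widetilde{\mathrm{GL}}{}_2^+(\R)$, so it has the same semistable objects. It is at distance at most one from $\sigma_G$, so it is bounded.

We have $\widetilde\dD_0=\bigoplus_{i=0}^{d-1}\cC(i,0)$. Let $\sigma_0^b$ be the stability condition on $\widetilde\dD_0$ which agrees with $\sigma^b$ on $\cC$ and is rotated by $2/d$ under $(1,0)$. Adding the variables $x_i$ requires only this symmetry. So Proposition~\ref{prop:div} and Remark~\ref{rmk:gep} give successive $\delta_k$-extensions $\sigma^b_k=(Z^b,\pP_k^b)$ on $\widetilde\dD_k$.

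By uniqueness of extensions, $\sigma_k^0=\widetilde\sigma_k$. The central charge $Z^b$ is affine in $b$. By Lemma~\ref{lem:ext}(iv), the slicing $\pP_k^b$ is continuous in $b$. Write $m^b$ for the mass, and put
\[
\mM_k=\{X\in\widetilde\dD_k:\sup_{b\in\R}m^b(X)<\infty\}.
\]
This is a triangulated subcategory by Lemma~\ref{lem:mass}. By Lemma~\ref{lem:ext}(iii), $X\in\mM_k$ if and only if $rX\in\mM_{k-1}$.

\begin{lem}\label{lem:convex}
The $\widetilde\sigma_k$-HN factors of an object $X\in\mM_k$ lie in $\mM_k$. If moreover $X\in\widetilde\pP_k(\phi)$, then every subobject of $X$ in $\widetilde\pP_k(\phi)$ lies in $\mM_k$.
\end{lem}
\begin{proof}
Fix $b_0$, and let $X_i$ be the $\sigma_k^{b_0}$-HN factors of $X$. For $b$ near $b_0$, the $\sigma_k^b$-phases of the $X_i$ lie in small disjoint intervals. So
\begin{equation}\label{eq:conv}
m^b(X)=\sum_im^b(X_i)\ge\sum_i|Z^b(X_i)|,
\end{equation}
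with equality at $b_0$. By \eqref{eq:rho}, the function $m^b(X)$ is continuous at $b_0$. The right side of \eqref{eq:conv} is convex in $b$. Thus $m^b(X)$ is a continuous function with a local supporting line at every point, so it is convex. Being bounded on $\R$, it is constant.

The right side of \eqref{eq:conv} then has a local maximum at $b_0$, so it is constant near $b_0$. Hence equality holds in \eqref{eq:conv} near $b_0$, and the $X_i$ remain semistable. The HN filtration of $X$ is therefore locally constant in $b$, hence independent of $b$. This gives $m^b(X_i)\le m^b(X)$ for all $b$, which is the first claim.

Now let $0\to X'\to X\to X''\to0$ be exact in $\widetilde\pP_k(\phi)$. The affine function $Z^b(X)$ is bounded, hence constant, so $X\in\pP_k^b(\phi)$ for all $b$. The set $\Omega$ of $b$ with $X',X''\in\pP_k^b(\phi)$ is closed and contains $0$.

For $b$ near $b_0\in\Omega$, the triangle $X''[-1]\to X'\to X$ gives $X'\in\pP_k^b((\phi-1,\phi])$, so $\theta^b_\phi(X')\le0$. This function is affine in $b$ and vanishes at $b_0$, so it vanishes identically. Hence $X'\in\pP^b_k(\phi)$, and symmetrically $X''\in\pP_k^b(\phi)$. So $\Omega=\R$, and $m^b(X')\le m^b(X)$ for all $b$.
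\end{proof}

\subsection{Semistability of products}
Let $\qQ_k(\phi)\subset\widetilde\dD_k$ be the extension closure of the objects $E\boxtimes F$, where $E\in\pP_k(\phi-\phi')$ and $F\in\cC$ is stable of phase $\phi'$. Let $\mM_k'$ be the triangulated subcategory generated by all the $\qQ_k(\phi)$.

\begin{lem}\label{lem:slice}
The categories $\qQ_k(\phi)$ form a slicing of $\mM'_k$, compatible with $\widetilde Z$.
\end{lem}
\begin{proof}
In view of \eqref{eq:kun}, only the existence of HN filtrations needs proof. An object of $\mM_k'$ has a finite filtration with factors $E_i\boxtimes F_i$, where $E_i$ is nonzero and semistable and $F_i$ is stable of phase $\phi'$. By the support property we can choose one minimizing $\sum m(E_i)m(F_i)$.

Suppose $\phi(E_i)<\phi(E_{i+1})$. By \eqref{eq:kun}, the class of the extension between these two factors lies in
\[
\Hom(E_{i+1},E_i[1])\otimes\Hom(F_{i+1},F_i).
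\]
If it is nonzero, then $F_{i+1}\cong F_i$ and the second space is $\C$. The extension is then $E\boxtimes F_i$, for a nonsplit extension $E$ of $E_{i+1}$ by $E_i$. Using the HN filtration of $E$ instead would decrease the sum, by Lemma~\ref{lem:mass}. So the class is zero, and the two factors can be exchanged. After finitely many exchanges the phases are non-increasing.
\end{proof}

\begin{prop}\label{prop:prod}
For all $k$ we have $\mM_k=\mM_k'$ and $\widetilde\pP_k(\phi)\cap\mM_k=\qQ_k(\phi)$.
\end{prop}
\begin{proof}
An object of $\cC$ has bounded mass under the shears exactly when all its HN phases lie in $\phi'+\Z$. This proves the case $k=0$.

Assume the statement for $k-1$, and put $\delta=\delta_k$. Then $r\mM_k'\subset\mM_{k-1}$, so $\mM_k'\subset\mM_k$. Also $\qQ_k(\phi)\subset\eE_\phi$.

Let $0\ne X\in\mM_k$, and put $X_N=\Cone(x_k^N\colon T^{-N}X\to X)$. By \eqref{eq:x}, this is an iterated extension of objects of $j\mM_{k-1}=j\mM'_{k-1}\subset\mM_k'$. Choose $\phi$, and then $N$, such that
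\[
\psi^-(X)>\phi+\delta,\qquad\psi^+(T^{-N}X[1])<\phi-\delta.
\]
Compare the triangle $X\to X_N\to T^{-N}X[1]$ with the truncation $X'\to X_N\to X''$ at $\phi$ for the slicing $\qQ_k$. By (A),
\[
\Hom(X,X'')=\Hom(X',T^{-N}X[1])=0.
\]
So there are morphisms $X\to X'$ and $X'\to X$ over $X_N$. They are mutually inverse, because $\Hom(X,T^{-N}X)=0$ by (A), and $\Hom(X',X''[-1])=0$. Hence $X\in\mM_k'$.

By Lemmas~\ref{lem:convex} and \ref{lem:slice}, both $\widetilde\pP_k\cap\mM_k$ and $\qQ_k$ define $\delta$-extensions of $\widetilde\sigma_{k-1}$ along $r\colon\mM_k\to\widetilde\dD_{k-1}$. They agree by Lemma~\ref{lem:ext}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:TS}]
By Proposition~\ref{prop:prod} and a Jordan--H\"older filtration of $F$, the object $X=E\boxtimes F$ is semistable of phase $\phi+\phi'$. So is $p_*X=E\otimes_\C F$, by Lemma~\ref{lem:cover}.

Suppose that $E$ and $F$ are stable. By Lemma~\ref{lem:convex} and Proposition~\ref{prop:prod}, a nonzero subobject of $X$ in $\widetilde\pP_n(\phi+\phi')$ lies in $\qQ_n(\phi+\phi')$. It therefore contains some $E'\boxtimes F'$, with $E'$ and $F'$ stable of phases $\phi$ and $\phi'$. By \eqref{eq:kun}, the inclusion $E'\boxtimes F'\to X$ is an isomorphism. So $X$ is stable, and $p^*p_*X$ is a sum of $d$ stable objects $X(i,-i)$.

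Let $0<i<d$. By \eqref{eq:kun} and a comparison of phases, $X(i,-i)\cong X$ if and only if $i=d/2$, $\tau^{d/2}E\cong E[1]$ and $\tau^{d/2}F\cong F[1]$.

If $G$ is a nonzero subobject of $p_*X$ of the same phase, then $p^*G$ is invariant under the twist $(1,-1)$. So it contains every isomorphism class among the $X(i,-i)$. Outside the exceptional case there are $d$ such classes, and $G=p_*X$. In the exceptional case there are $d/2$ classes. The algebra $\operatorname{End}(p_*X)=\bigoplus_i\Hom(X,X(i,-i))$ is then $\Z/2$-graded, and is spanned by the identity and an invertible odd element. So it is $\C\times\C$, and $p_*X$ has two nonzero summands. Each has pull-back of length $d/2$, hence is stable.
\end{proof}

\begin{thebibliography}{BDFIK}
\bibitem[ALT]{ALT} A.~Aravena, P.~Liu and J.~Tevelev, \emph{Gepner stability conditions on hypersurface categories}, arXiv:2611.05350.
\bibitem[BDFIK]{BDFIK} M.~Ballard, D.~Deliu, D.~Favero, M.~U.~Isik and L.~Katzarkov, \emph{On the derived categories of degree $d$ hypersurface fibrations}, arXiv:1409.5568.
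\bibitem[BFK]{BFK} M.~Ballard, D.~Favero and L.~Katzarkov, \emph{A category of kernels for equivariant factorizations and its implications for Hodge theory}, Publ. Math. IH\'ES \textbf{120} (2014).
\bibitem[BMP]{BMP} M.~Bertolini, I.~Melnikov and M.~R.~Plesser, \emph{Hybrid conformal field theories}, JHEP \textbf{05} (2014), 043.
\bibitem[BB]{BB} A.~Bia\l ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. \textbf{98} (1973).
\bibitem[Bri]{Bri} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. \textbf{166} (2007).
\bibitem[EP]{EP} A.~Efimov and L.~Positselski, \emph{Coherent analogues of matrix factorizations and relative singularity categories}, Algebra Number Theory \textbf{9} (2015).
\bibitem[Fan]{Fan} Y.-W.~Fan, \emph{Special Lagrangians and Bridgeland stable objects beyond geometric stability conditions: the product case}, arXiv:2602.03041.
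\bibitem[Ike]{Ike} A.~Ikeda, \emph{Mass growth of objects and categorical entropy}, Nagoya Math. J. \textbf{244} (2021).
\bibitem[KST]{KST} H.~Kajiura, K.~Saito and A.~Takahashi, \emph{Matrix factorizations and representations of quivers II: type ADE case}, Adv. Math. \textbf{211} (2007).
\bibitem[Kin]{Kin} A.~King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. \textbf{45} (1994).
\bibitem[Lan]{Lan} S.~Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. \textbf{101} (1975).
\bibitem[Li]{Li} C.~Li, \emph{A remark on stability conditions on smooth projective varieties}, arXiv:2601.22994.
\bibitem[Liu]{Liu} Y.~Liu, \emph{Stability conditions on product varieties}, J. Reine Angew. Math. \textbf{770} (2021).
\bibitem[OAI]{OAI} OpenAI, \emph{A Gepner stability condition on every smooth quintic threefold}, preprint (2026), github.com/openai/math.
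\bibitem[Orl]{Orl} D.~Orlov, \emph{Derived categories of coherent sheaves and triangulated categories of singularities}, Progr. Math. \textbf{270} (2009).
\bibitem[Pol]{Pol} A.~Polishchuk, \emph{Constant families of t-structures on derived categories of coherent sheaves}, Mosc. Math. J. \textbf{7} (2007).
\bibitem[Shi]{Shi} I.~Shipman, \emph{A geometric approach to Orlov's theorem}, arXiv:1012.5282.
\bibitem[Tak]{Tak} A.~Takahashi, \emph{Matrix factorizations and representations of quivers I}, arXiv:math/0506347.
\bibitem[Tod1]{Tod1} Y.~Toda, \emph{Gepner type stability conditions on graded matrix factorizations}, arXiv:1302.6293.
\bibitem[Tod2]{Tod2} Y.~Toda, \emph{Gepner type stability condition via Orlov/Kuznetsov equivalence}, arXiv:1308.3791.
\bibitem[Wal]{Wal} J.~Walcher, \emph{Stability of Landau--Ginzburg branes}, arXiv:hep-th/0412274.
\bibitem[Wu]{Wu} D.~Wu, \emph{Construction of stability conditions on some Kuznetsov components}, arXiv:2611.02388.
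\end{thebibliography}

\end{document}
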